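\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\A{\mathcal{A}}
\def\G{\mathcal{G}}
\def\one{\mathbf{1}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}

\title[The spectrum of Kochergin and Arnold flows]{The maximal summand and the spectrum of Kochergin and Arnold flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study special flows whose roof function $f$ has finitely many singularities, so that nearby orbits are sheared by the ergodic sums of the non-integrable observable $f'$. For power singularities of any common order $\gamma>0$, we prove that the flow has countable Lebesgue spectrum over every irrational rotation, and over every aperiodic interval exchange whose discontinuities are singularities of $f$. This answers a question of Fayad, Forni and Kanigowski, who treated $\gamma$ close to $1$ and almost every rotation. The result covers every irrational linear flow on $\T^2$ with non-degenerate stopping points. We also prove countable Lebesgue spectrum for Arnold flows: it holds for every roof with asymmetric logarithmic singularities, over almost every rotation.
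\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $R$ be an invertible map of the circle $\T$ preserving the Lebesgue measure $\lambda$, and write $S_n(\varphi)=\sum_{k=0}^{n-1}\varphi\circ R^k$. When $\varphi$ is not integrable, one summand can outweigh all the earlier ones. Kanigowski and Schindler \cite{KS} determined when this happens over an irrational rotation. For a pole of order greater than one, $\varphi\circ R^n/S_n(\varphi)$ is almost surely unbounded for every angle. For a pole of order one this is decided by an arithmetic series, which diverges for almost every angle. They used these sums to study time averages of the linear flows with stopping points considered in \cite{AG}.

The same sums govern the mixing properties of surface flows with fixed points. Such a flow is represented as a \emph{special flow} $(T_t)$ over $R$ under a roof $f$. Points of
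\[
X=\{(x,s):x\in\T,\ 0\le s<f(x)\}
\]
move upwards at unit speed, $(x,f(x))$ is identified with $(Rx,0)$, and $dx\,ds$ is invariant. Nearby orbits are sheared at the rate $S_n(f')$. A stopping point or a degenerate saddle gives $f'$ a pole of order greater than one, and a non-degenerate saddle gives it a pole of order one. In finite measure, mixing was proved by Kochergin \cite{Ko} in the first case. In the second case it was conjectured by Arnold \cite{Ar} for asymmetric singularities, and proved for typical $R$ by Sinai and Khanin \cite{SK}, Ulcigrai \cite{Ul} and Ravotti \cite{Ra}.

Much less is known about the spectrum of these mixing flows. We say that $(T_t)$ has \emph{countable Lebesgue spectrum} if its action on the orthogonal complement of the invariant functions in $L^2(X)$ is unitarily equivalent to translation on $L^2(\R;\ell^2)$. Fayad, Forni and Kanigowski \cite{FFK} proved this over almost every rotation when $f$ has one singularity $|x|^{-\gamma}$ with $\gamma<1$ very close to $1$. They asked whether Kochergin flows always have Lebesgue spectrum. Their proof shows that correlations are square integrable, and this is where the strong singularity is used. The spectral type of Arnold flows has been an open problem, see \cite{FK}. The known rate of mixing for them is logarithmic \cite{Ra}, and symmetric logarithmic singularities can give singular spectrum \cite{CFKU}.

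We treat power singularities in Subsection \ref{ss:power} and logarithmic ones in Subsection \ref{ss:log}.

\subsection{Lebesgue spectrum for power singularities}\label{ss:power}
Let $Z\subset\T$ be finite and non-empty, and put $d(x)=\dist(x,Z)$. Let $R$ be an \emph{interval exchange}, that is, a bijection of $\T$ which is a translation on each half-open arc between consecutive points of $Z$. Rotations are included. All roofs belong to $C^2(\T\setminus Z)$ and satisfy $\inf f>0$.

We say that $f$ has \emph{power singularities of order} $\gamma>0$ if the following holds. On each side of each point of $Z$, either $f''$ is bounded or $f''\asymp d^{-2-\gamma'}$ for some $\gamma'\in[0,\gamma]$, and the value $\gamma'=\gamma$ occurs. The value $\gamma'=0$ corresponds to a logarithmic singularity. For $\gamma\ge1$ the invariant measure is infinite.

\begin{theorem}\label{thm:power}
Let $f$ have power singularities of order $\gamma>0$. The special flow has countable Lebesgue spectrum in each of the following cases:
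\begin{enumerate}
\item[(i)] $\gamma'=\gamma$ on both sides of every point of $Z$, and $R$ has no periodic point;
\item[(ii)] for every $\epsilon>0$, all orbit segments of $R$ of length $n$ are $O(n^{-1+\epsilon})$-dense.
\end{enumerate}
\end{theorem}

Case (i) involves no Diophantine condition and does not require ergodicity. It contains the Kochergin flows of \cite{FFK} for every exponent and every irrational angle. Case (ii) allows singularities of different types. Its hypothesis holds for rotations of Roth type, and for almost every irreducible interval exchange by the balance, positivity and growth estimates in \cite[Proposition 3.2]{Ul}.

\begin{corollary}\label{cor}
The following flows have countable Lebesgue spectrum.
\begin{enumerate}
\item[(a)] The flow of $\varphi\cdot(1,\alpha)$ on $\T^2$, with the invariant measure $dx\,dy/\varphi$. Here $\alpha$ is any irrational number, and $\varphi\ge0$ is any $C^2$ function which has zeros, all of them non-degenerate.
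\item[(b)] Every smooth area-preserving flow without saddle connections on a closed orientable surface of genus at least two, if all its fixed points have local Hamiltonian $\operatorname{Im}z^m$ with the same $m\ge3$.
\end{enumerate}
\end{corollary}

To prove Theorem \ref{thm:power} we sort orbit segments by their closest approach $r$ to $Z$, that is, by the size of their maximal summand. We then estimate spectral densities in $L^1$ instead of $L^2$. An arc of length about $r$ travels without shearing for about $r^{-1/(1+\gamma)}$ steps, and Plancherel's theorem gives square root cancellation over these steps. Together with the later shearing, this saves essentially $r^{\gamma^2/(2+2\gamma)}$, a positive power for every $\gamma>0$.

\subsection{Lebesgue spectrum for asymmetric logarithmic singularities}\label{ss:log}
We say that $f$ has \emph{asymmetric logarithmic singularities} if
\[
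f(x)=f_0(x)-\sum_{z\in Z}\big(A_z\log\{x-z\}+B_z\log\{z-x\}\big),
\qquad \kappa:=\sum_{z\in Z}(B_z-A_z)\ne0,
\]
where $A_z,B_z\ge0$, $f_0''=O(1/d)$, and $\{\cdot\}$ is the fractional part.

\begin{theorem}\label{thm:log}
Let $f$ have asymmetric logarithmic singularities. For almost every $\alpha$, the special flow under $f$ over the rotation by $\alpha$ has countable Lebesgue spectrum.
\end{theorem}

\begin{remark}
These special flows represent the ergodic components of Arnold's flows on $\T^2$. Cutting the torus along a closed transversal and regluing it with a twist changes $\alpha$ and keeps $f$, so the theorem applies to almost every twist of a given flow. The exceptional set of $\alpha$ may depend on $f$. We do not treat purely logarithmic roofs over general interval exchanges.
\end{remark}

In this case $S_N(f')$ is usually close to $\kappa N\log N$. The past and the future of an observable therefore oscillate in opposite directions, and they are nearly orthogonal. This fails with probability about $1/\log N$, when the maximal summand competes with the whole sum. These probabilities are not summable over dyadic $N$, which is the divergence at work in \cite{KS}. We gain a further power of $\log N$ by observing that a small change of $\alpha$ acts on the exceptional orbits like a free Schr\"odinger evolution.

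The separation of past and future is reminiscent of the method of Enss \cite{En}, the summation over scales is modelled on Zygmund's theorem on Riesz products \cite{Zy}, and the dispersion is exploited by the usual $TT^*$ argument. In both theorems we obtain infinite multiplicity from nearly diagonal matrices of spectral densities, an idea taken from \cite{FFK}.

\section{Proofs}
We write $a\lesssim b$ for $a=O(b)$, and $a\asymp b$ if also $b\lesssim a$. We put $x_k=R^kx$ and $S_{-n}(f)=-S_n(f)\circ R^{-n}$. After rescaling time we may assume $f\ge1$. The letter $\Xi$ denotes a compact interval in $\R\setminus\{0\}$. Let
\[
\widehat a(\xi)=\int a(t)e^{-i\xi t}dt,\qquad \|a\|_A=\tfrac1{2\pi}\|\widehat a\|_1 .
\]
By Plancherel's theorem,
\begin{equation}\label{eq:conv}
\Big\|\int a(\cdot+s)\overline{b(s)}\,ds\Big\|_A\le\|a\|_2\|b\|_2 .
\end{equation}

Let $\Psi\in C_c^\infty((0,1))$ be real and non-zero, and let $\psi=\Psi'$. Then $\widehat\psi\neq0$ almost everywhere. For $h\in L^2(\T)$ put $g_h(x,s)=h(x)\psi(s)$, so that
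\[
g_h(T_t(x,0))=\sum_{n\in\Z}h(x_n)\psi(t-S_n(f)(x)).
\]
The Fourier transform of $\Gamma_{h_1,h_2}(t)=\langle g_{h_1}\circ T_t,g_{h_2}\rangle$ is $2\pi$ times a spectral measure. In the sense of distributions,
\begin{equation}\label{eq:series}
\widehat\Gamma_{h_1,h_2}(\xi)=|\widehat\psi(\xi)|^2\sum_{n\in\Z}\langle V_\xi^nh_1,h_2\rangle,
\qquad V_\xi h=e^{-i\xi f}\,h\circ R .
\end{equation}

\begin{lemma}\label{lem:crit}
The flow has countable Lebesgue spectrum if the following hold for every $\Xi$.
\begin{enumerate}
\item[(a)] $\widehat\Gamma_{h,h}$ is absolutely continuous on $\Xi$ for every $\Psi$ and a dense set of $h$.
\item[(b)] For some $\Psi$ and every $D$, one can choose $h_1,\dots,h_D$ making all the norms $\|\widehat\Gamma_{h_a,h_b}-\delta_{ab}|\widehat\psi|^2\|_{L^1(\Xi)}$ arbitrarily small.
\end{enumerate}
\end{lemma}

\begin{proof}
The functions $g_h$ are orthogonal to the invariant functions, so their spectral measures have no atom at $0$. Conversely, let $u$ be orthogonal to $g_h\circ T_t$ for all $h,t,\Psi$. Then for almost every $x$ the function $s\mapsto u(T_s(x,0))$ has distributional derivative zero, so $u$ is invariant. Thus (a) gives absolutely continuous spectrum. The rank of a matrix of spectral densities is almost everywhere at most the spectral multiplicity. Passing to an almost everywhere convergent sequence in (b), we see that the multiplicity is at least $D$ almost everywhere.
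\end{proof}

We will verify (b) with random functions.

\begin{lemma}\label{lem:random}
Let $Y$ be a union of disjoint arcs of length $w$, with $\lambda(Y)\gtrsim1$. There are random functions $h_1,\dots,h_D$, depending only on these arcs, with $|h_a|+w\Lip(h_a)\lesssim1$ and the following property. Let $m_n:\T\to\mathbb C$ satisfy $|m_n|\le1$ and $m_0=1$. Suppose that for each $x\in Y$ the points $x_n$ with $m_n(x)\ne0$ are $W$-separated, where $W>w$. Then
\[
\mathbb E\Big|\sum_{n\in\Z}\int m_n\,(h_a\circ R^n)\,\overline{h_b}\,d\lambda-\delta_{ab}\Big|^2\lesssim \frac wW .
\]
\end{lemma}

\begin{proof}
Put equal tent functions $b_l$ on the arcs, with $\sum_l\|b_l\|_2^2=1$. Let $h_a=\sum_l\zeta_{a,l}b_l$, where the $\zeta_{a,l}$ are independent and uniform on the unit circle. The sum in question is $\sum_{l,l'}\zeta_{a,l'}\overline{\zeta_{b,l}}A_{l,l'}$, where $A_{l,l'}=\sum_n\int m_n(b_{l'}\circ R^n)b_l\,d\lambda$. Separation gives
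\[
A_{l,l}=\|b_l\|_2^2,\qquad |A_{l,l'}|\lesssim w,\qquad \sum_{l,l'}|A_{l,l'}|\lesssim1/W.
\]
If $a=b$, the terms with $l=l'$ add up to $1$. In all cases the remaining products $\zeta_{a,l'}\overline{\zeta_{b,l}}$ are orthonormal.
\end{proof}

\subsection{Proof of Theorem \ref{thm:power}}
In both cases $R$ has no periodic point, and $|f'|\lesssim d^{-1-\gamma}$. Choose $C_0$ with $\omega:=f''+C_0\ge1$. Then $\omega(x)\asymp\omega(y)$ whenever $\dist(x,y)\le d(x)/2$. In case (i) we have $\omega\asymp d^{-2-\gamma}$.

The first lemma replaces Diophantine conditions. It says that a long orbit segment which avoids $Z$ is a drifting periodic orbit.

\begin{lemma}\label{lem:spiral}
Suppose that $d(x_k)>s$ for $a\le k<b$.
\begin{enumerate}
\item[(a)] If $|\delta|\le s$, the relation $x_{k+q}=x_k+\delta$ holds either for all $k\in[a,b]$ or for none.
\item[(b)] Suppose that two of $x_a,\dots,x_b$ are at distance less than $s$, as is automatic when $b-a\ge1/s$. Let $q\ge1$ be least such that $x_{a+q}=x_a+\delta$ with $|\delta|<s$. Then $q\le1/s$ and $q\le b-a\le2q/|\delta|<\infty$. Among $x_a,\dots,x_{b-1}$, the minimum of $d$ is attained in the first $q$ or the last $q$ points, and any $q$ consecutive points include one with $d\le2/q$.
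\end{enumerate}
\end{lemma}

\begin{proof}
For $a\le k<b$ we have $R(x_k+\delta)=x_{k+1}+\delta$. Since $R$ is injective, the relations at $k$ and at $k+1$ are equivalent. This proves (a).

By (a), $q\le b-a$ and any $q$ consecutive points are $s$-separated, so $q\le1/s$. Also $\delta\ne0$. The points whose indices lie in one class modulo $q$ form a progression of step $\delta$ inside one component of $\T\setminus Z$, and $d$ is concave on that component. This bounds $b-a$ and locates the minimum.

Suppose that $d>2/q$ on a set $P$ of $q$ consecutive points. Two of them, $p<q$ steps apart, differ by some $\delta'$ with $s\le|\delta'|\le1/q$. By (a), $R^py=y+\delta'$ for all $y\in P$. Hence $P$ contains $y+\delta'$ or $y+\delta'-\delta$. Both displacements have the sign of $\delta'$ and size at most $2/q$. Iterating them, we go round the circle within $P$ and come within $2/q$ of $Z$, a contradiction.
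\end{proof}

The next lemma is a van der Corput estimate for a family of phases.

\begin{lemma}\label{lem:osc}
Let $I$ be a compact interval of length $w$. Consider finitely many $\phi_n\in C^2(I)$, all convex or all concave, with $|\phi_n''|\asymp\mu_n>0$ and $\phi_n\ge\phi_{n'}+1$ for $n>n'$. Let $|b_n|+w\Lip(b_n)\lesssim1$, and put $p_n=\sqrt{\mu_n}+\min_I|\phi_n'|$. Then
\[
\int_\R\Big|\sum_n\int_Ib_n(y)\psi(t-\phi_n(y))\,dy\Big|^2dt\lesssim\sum_n\frac1{p_n\sqrt{\mu_n}} .
\]
\end{lemma}

\begin{proof}
By reflection we may assume convexity. Let $a_n(t)$ be the $n$th inner integral, and put $\tau_n=\min_I\phi_n$ and $s=t-\tau_n$. If $s\le0$, then $a_n(t)=0$. If $0<s\le2$, the integrand is supported on a set of measure $O(1/p_n)$.

Let $s>2$. On the support of the integrand, convexity gives
\[
|\phi_n'|\gtrsim\max\{p_n,\ \sqrt{\mu_ns},\ s/w\}.
\]
In particular the support has measure $O(p_n^{-1/2}(\mu_ns)^{-1/4})$. Integrate by parts, using $\psi(t-\phi_n)=-\partial_y\Psi(t-\phi_n)/\phi_n'$. On the support we have $|(b_n/\phi_n')'|\lesssim1/s$. Each endpoint $e_1,e_2$ of $I$ contributes $O(|\Psi(t-\phi_n(e_l))|/p_n)$. Thus, for all $t$,
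\[
|a_n(t)|\lesssim p_n^{-1/2}\mu_n^{-1/4}\sum_{\tau\in\{\tau_n,\phi_n(e_1),\phi_n(e_2)\}}(1+|t-\tau|)^{-5/4}.
\]
Each of the sequences $\tau_n$, $\phi_n(e_1)$, $\phi_n(e_2)$ is $1$-separated. The Cauchy--Schwarz inequality in $n$, followed by integration in $t$, finishes the proof.
\end{proof}

We now sort the correlations by the closest approach. For $g,g'\in L^2(X)$, let $\Gamma^r(g,g')(t)$ be the integral of $(g\circ T_t)\overline{g'}$ over the points whose orbit does not cross the roof above $\{d\le r\}$ between times $0$ and $t$. By Lemma \ref{lem:spiral}, every orbit of $R$ visits $\{d\le r\}$ in both directions. Cutting along this part of the roof therefore decomposes $X$ into orbit segments, on which the flow is a translation. We apply \eqref{eq:conv} on each segment and integrate, to get
\begin{equation}\label{eq:trivial}
\|\Gamma^r(g,g')\|_A\le\|g\|_2\|g'\|_2 .
\end{equation}
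Put $\Gamma^r_{h_1,h_2}=\Gamma^r(g_{h_1},g_{h_2})$. As $r\to0$, this converges boundedly to $\Gamma_{h_1,h_2}$.

\begin{proposition}\label{prop:power}
There is $\epsilon>0$ with the following property. If $r$ is small, $|h_1|,|h_2|\le1$ and $\Lip(h_1),\Lip(h_2)\le r^{-1-\epsilon}$, then
\[
\|\Gamma^r_{h_1,h_2}-\Gamma^{2r}_{h_1,h_2}\|_A\lesssim r^{\epsilon/2}.
\]
\end{proposition}

\begin{proof}
We take $\epsilon$ small in terms of $\gamma$. A constant $C$ in an exponent depends only on $\gamma$. Let
\[
N=\lfloor r^{-1/(1+\gamma)}\rfloor,\qquad r_1=r^{\epsilon+1/(1+\gamma)},\qquad
w\asymp r^\epsilon r_1^{1+\gamma}=r^{1+(2+\gamma)\epsilon},
\]
with $1/w\in\N$. Divide $\T$ into arcs of length $w$, called \emph{cells}. Let $d_n(y)$ be the minimum of $d$ over the points occurring in $S_n(f)(y)$, with $d_0=\infty$. If $d_n(y)>r$, then the iterates $R^k$ with $k$ between $0$ and $n$ are translations on the $r$-neighbourhood of $y$.

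\smallskip
\emph{Step 1: removing an exceptional set.} Let $Y$ be the set of $x$ satisfying one of the following:
\begin{itemize}
\item $d(x_k)\le2r$ for some $|k|\le r^{-1+\epsilon}$;
\item $d(x_k)$ is within $w$ of $r$ or of $2r$ for some $|k|\le1/r$.
\end{itemize}
The set $Y$ has measure $O(r^\epsilon)$ and $O(1/r)$ components. Hence its $w$-neighbourhood also has measure $O(r^\epsilon)$. Put
\[
\widetilde h=h_1\min\{1,\dist(\cdot,Y)/w\}.
\]
Then $\Lip(\widetilde h)\lesssim1/w$ and $\|h_1-\widetilde h\|_2\lesssim r^{\epsilon/2}$. We discard the cells which meet $Y$.

Call $n$ \emph{active} for a remaining cell $I$ if some $y\in I$ satisfies $r<d_n(y)\le2r$ and $y_n\notin Y$. By Lemma \ref{lem:spiral}, the minimum $d_n(y)$ is attained within $1/r$ steps of $y$ or of $y_n$. As neither point lies in $Y$, we get $r+w<d_n(y)<2r-w$. Consequently $r<d_n\le2r$ on all of $I$ when $n$ is active. When $n$ is not active, the function $\one_{\{r<d_n\le2r\}}\,\widetilde h\circ R^n$ vanishes on $I$.

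\smallskip
\emph{Step 2: convexity of the phases.} In this step and the next we take $n>0$. Negative $n$ are treated in the same way, following orbits backwards, and give concave phases. For active $n$, with $y$ as above, we claim that
\begin{equation}\label{eq:mu}
\mu_n:=S_n(\omega)(y)\gtrsim n\,r^{-1-\gamma+C\epsilon}.
\end{equation}
In case (ii) we have $n>r^{-1+\epsilon}$, because $y\notin Y$. Density gives a summand $\gtrsim n^{(1-\epsilon)(2+\gamma)}$, and \eqref{eq:mu} follows.

In case (i) the maximal summand is $\gtrsim r^{-2-\gamma}$, which suffices if $n\le1/r$. If $n>1/r$, let $q,\delta$ be given by Lemma \ref{lem:spiral} with $s=r$. The closest approach occurs within $q$ steps of $y$ or of $y_n$, so $q>r^{-1+\epsilon}$. Any $q$ consecutive points contribute $\gtrsim q^{2+\gamma}$. Hence $\mu_n\gtrsim nq^{1+\gamma}$, which proves the claim.

In particular $\mu_n$ is much larger than $C_0n$. Thus $\phi_n:=S_n(f)$ satisfies $\phi_n''\asymp\mu_n$ on $I$.

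\smallskip
\emph{Step 3: summing over $n$.} We show that, after discarding further cells of total measure $O(w/r)$,
\begin{equation}\label{eq:active}
\sum_{n\text{ active}}\frac1{p_n\sqrt{\mu_n}}\lesssim r^{1+\gamma-C\epsilon},
\qquad p_n=\sqrt{\mu_n}+\min_I|\phi_n'| .
\end{equation}
Let $B=4+2\gamma$. By \eqref{eq:mu}, the $n$th term is $O(r^{1+\gamma-C\epsilon}/n)$. This handles $n\le r^{-B}$. In case (ii) there are no other active $n$, by density.

Suppose that in case (i) the cell $I$ has an active $n>r^{-B}$. The numbers $q,\delta$ of Step 2 are the same for all such $n$, since $q$ is the first time at which the points of $I$ return to distance less than $r$. They are also the same for all such cells in the $r/2$-neighbourhood of $y$. On this neighbourhood $S_q(f'')\gtrsim q^{2+\gamma}\ge1/w$, so only $O(1)$ of these cells contain a point with $|S_q(f')|<1$. We discard them. In total $O(1/r)$ cells are discarded in this way.

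On a remaining cell, every active $n$ satisfies $n\le2/(r|\delta|)$. So the sum of $1/n$ over active $n\ge r^B/|\delta|$ is $O(\log(1/r))$, which handles this range. If $r^{-B}<n<r^B/|\delta|$, the total drift is less than $r^B$. Comparing each period with the first one gives, on $I$,
\[
\phi_n'=\lfloor n/q\rfloor S_q(f')+O(nr^{B-2-\gamma})+O(qr^{-1-\gamma}).
\]
Hence $|\phi_n'|\gtrsim nr$. These $n$ contribute at most a constant times $r^{-1}\sum_{n>r^{-B}}n^{-3/2}\lesssim r^{1+\gamma}$. This proves \eqref{eq:active}.

Now apply Lemma \ref{lem:osc} to positive and to negative $n$ separately. On every remaining cell we obtain
\begin{equation}\label{eq:aI}
\|a_I\|_2^2\lesssim r^{1+\gamma-C\epsilon},\qquad
a_I(t):=\sum_{n\text{ active}}\int_I\widetilde h(y_n)\,\psi(t-S_n(f)(y))\,dy .
\end{equation}

\smallskip
\emph{Step 4: cells do not shear during $N$ steps.} Let $\Sigma=S_N(d^{-1-\gamma})$. Removing the set $\{d_N<r_1\}$ and applying Markov's inequality to the rest, we find
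\[
\lambda\{\Sigma>r_1^{-1-\gamma}\}\lesssim Nr_1\le r^\epsilon .
\]
We discard the cells contained in this set. Each remaining cell $I$ contains a point $y^I$ with $\Sigma(y^I)\le r_1^{-1-\gamma}$. For $y\in I$ and $0\le k<N$ we then have $d(y_k)>2r$ and
\begin{equation}\label{eq:freeze}
|S_k(f)(y)-S_k(f)(y^I)|+|h_2(R^ky)-h_2(R^ky^I)|\lesssim r^\epsilon .
\end{equation}

The map $(y,s)\mapsto T_s(y,0)$ makes $\mathcal D=\{(y,s):0\le s<S_N(f)(y)\}$ an $N$-fold cover of $X$, measure preserving on each sheet. The lift of $g_{h_2}$ is
\[
v(y,s)=\sum_{k=0}^{N-1}h_2(y_k)\psi(s-S_k(f)(y)).
\]
Let $\widetilde v(y,s)=v(y^I,s)$ if $y$ lies in a remaining cell $I$, and $\widetilde v(y,s)=0$ otherwise. By \eqref{eq:freeze}, $\widetilde v$ is supported in $\mathcal D$ and $\|v-\widetilde v\|_2^2\lesssim Nr^\epsilon$. Hence the average $\widetilde g$ of $\widetilde v$ over the sheets satisfies $\|g_{h_2}-\widetilde g\|_2\lesssim r^{\epsilon/2}$. By \eqref{eq:trivial}, replacing $(g_{h_1},g_{h_2})$ with $(g_{\widetilde h},\widetilde g)$ costs $O(r^{\epsilon/2})$.

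The first $N$ iterates of a remaining cell avoid $\{d\le2r\}$. Together with Step 1, this gives
\[
(\Gamma^r-\Gamma^{2r})(g_{\widetilde h},\widetilde g)(t)=\frac1N\sum_I\int a_I(t+s)\,\overline{v(y^I,s)}\,ds .
\]
We have $\|v(y^I,\cdot)\|_2\lesssim\sqrt N$. By \eqref{eq:conv} and \eqref{eq:aI}, the $A$-norm of the right-hand side is
\[
\lesssim N^{-1/2}w^{-1}r^{(1+\gamma)/2-C\epsilon}\lesssim r^{\frac{\gamma^2}{2+2\gamma}-C'\epsilon},
\]
where $C'$ depends only on $\gamma$. For small $\epsilon$ this is at most $r^{\epsilon/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:power}]
Summing Proposition \ref{prop:power} over $r/2,r/4,\dots$ gives
\begin{equation}\label{eq:tail}
\|\Gamma_{h_1,h_2}-\Gamma^r_{h_1,h_2}\|_A\lesssim r^{\epsilon/2}
\end{equation}
under the same hypotheses. With \eqref{eq:trivial}, this proves condition (a) of Lemma \ref{lem:crit} for all Lipschitz $h$.

For condition (b), induce $R$ on a small neighbourhood of $Z$. This decomposes $\T$ into a bounded number of towers of arcs. One of them has width $W$ and height $H$ with $WH\gtrsim1$, and $W$ is as small as we please. Put $r=4/H$, so that $W<r\lesssim W$.

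Let $x$ lie in the lower half of this tower. We claim that the points $x_n$ with $d_n(x)>r$ are $W$-separated. Otherwise we apply Lemma \ref{lem:spiral} to them with $s=W$. By part (a), $\dist(x_q,x)<W$, which forces $q\ge H/2$. By part (b) the segment then contains a point with $d\le2/q\le r$, other than its last point. This is a contradiction.

Now apply Lemma \ref{lem:random} to arcs of length $r^{1+\epsilon}$ filling most of the lower half of the tower, with $m_n=\one_{\{d_n>r\}}e^{-i\xi S_n(f)}$. It gives
\[
\mathbb E\,\big\|\widehat{\Gamma^r}_{h_a,h_b}-\delta_{ab}|\widehat\psi|^2\big\|_{L^1(\Xi)}\lesssim r^{\epsilon/2}.
\]
Together with \eqref{eq:tail}, this proves (b).
\end{proof}

\subsection{Proof of Corollary \ref{cor}}
\begin{proof}
Choose a closed transversal avoiding the fixed points, and parametrize it by the flux. The return map is an irrational rotation in (a) and a minimal interval exchange in (b). Let $Z$ consist of the points which tend to a fixed point without returning.

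Near a point of $Z$, placed at $y=0$, the return time is a function with bounded second derivative plus one or more integrals $\int_{-a}^a\Phi(t,y)\,dt$. In (a), $\Phi$ is $1/\varphi$ in linear flow coordinates. In (b), $\Phi=\vartheta(z)|t+iy|^{2/m-2}$, where $t+iy=z^m$ and $\vartheta$ is smooth and positive. Put $\gamma=1$ in (a) and $\gamma=1-2/m$ in (b). In both cases
\[
\partial_y^2\Phi=\partial_y^2\Phi_0+o(|t+iy|^{-3-\gamma}),
\]
where $\Phi_0>0$ is even and homogeneous of degree $-1-\gamma$. The integral $\int_\R\Phi_0\,dt$ is a positive multiple of $|y|^{-\gamma}$. Hence $f''\asymp|y|^{-2-\gamma}$, and Theorem \ref{thm:power}(i) applies.
\end{proof}

\subsection{Proof of Theorem \ref{thm:log}}
Now $x_k=x+k\alpha$. We have $f\lesssim\log(1/d)$, $|f'|\lesssim1/d$ and $|f''|\lesssim1/d^2$. Throughout, $j$ is a large integer and
\[
N=2^j,\qquad j'=j-\lfloor\log_2j\rfloor,\qquad K=2^{j'}\asymp N/j,\qquad c=\tfrac1{20},\qquad\epsilon=\tfrac c6 .
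\]

We will use the large sieve in the following form. If the numbers $t_n$ are $1$-separated and the functions $b_n$ take values in a Hilbert space, then
\begin{equation}\label{eq:LS}
\int_\Xi\Big\|\sum_nb_n(\xi)e^{-i\xi t_n}\Big\|^2d\xi\lesssim\sum_n\|b_n\|_{C^1(\Xi)}^2 .
\end{equation}
For constant $b_n$ this is Plancherel's theorem for a sum of disjoint bumps. The general case follows from $b_n(\xi)=b_n(\xi_0)+\int_{\xi_0}^\xi b_n'$ and Minkowski's inequality.

Let $\A$ be the set of $\alpha$ for which the discrepancy of $(k\alpha)_{0\le k<n}$ is at most $C_1(\log n)^2/n$ for all $n\ge2$. By Khinchin's theorem these sets exhaust almost all $\alpha$ as $C_1\to\infty$, see \cite[Chapter 2]{KN}. So we fix $C_1$ and work on $\A$.

For an interval $P$ of at most $20N$ integers, let $M_P(x)$ be the sum of $1/d(x_k)$ over the $k\in P$ with $d(x_k)<j^2/N$. We apply Koksma's inequality to the functions below, cut off where $d<j^2/N$. For $\alpha\in\A$ it gives
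\begin{equation}\label{eq:Koksma}
\begin{gathered}
\sum_{k\in P}f'(x_k)=\kappa|P|\log N+O(N\log j+M_P(x)),\\
\sum_{k\in P}d(x_k)^{-1}\lesssim|P|j+N+M_P(x),\qquad
\sum_{k\in P}d(x_k)^{-2}\lesssim(N+M_P(x))^2 .
\end{gathered}
\end{equation}
In the same way, with $\bar f=\int f\,d\lambda$,
\begin{equation}\label{eq:time}
\sum_{k\in P}f(x_k)=|P|\bar f+O(j^3)\qquad\text{if }d(x_k)\ge N^{-4}\text{ for all }k\in P .
\end{equation}

Let $\G_j$ be the set of $\alpha$ such that $\dist(z+k\alpha,z')\ge j^{-c}/N$ for all $z,z'\in Z$ and $0<|k|\le20N$. Its complement has measure $O(j^{-c})$. For $\alpha\in\G_j$, the sum $M_P(x)$ without its maximal summand is $O(j^cN\log j)$. Put
\[
J=\{d<2j^{2\epsilon-1}/N\}.
\]
If $\alpha\in\G_j$, $y\in J$, and $P\subset[-8N,8N]$ does not contain $0$, it follows that
\begin{equation}\label{eq:single}
\min_{k\in P}d(y_k)\gtrsim j^{-c}/N,\qquad M_P(y)\lesssim j^{2c}N .
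\end{equation}

Next we decompose the series \eqref{eq:series}. Given $h$, and writing $V=V_\xi$, put
\[
u_j=N^{-1/2}\sum_{n=0}^{N-1}V^nh,\qquad\rho_j=\|u_j\|_{L^2(\T)}^2,\qquad\widetilde\rho_j=2\rho_{j+1}-\rho_j .
\]
These depend on $\xi$ and $\alpha$. By \eqref{eq:LS}, $\int_\Xi\rho_j\lesssim\|h\|_2^2$. Expanding the squares gives
\begin{equation}\label{eq:VP}
\widetilde\rho_j=\sum_{|n|<2N}\min\{1,2-|n|/N\}\,\langle V^nh,h\rangle ,
\end{equation}
so $|\widehat\psi|^2\widetilde\rho_j\to\widehat\Gamma_{h,h}$ as distributions. From $u_{j+1}=(u_j+V^Nu_j)/\sqrt2$ we obtain
\begin{equation}\label{eq:G}
G_j:=\widetilde\rho_{j+1}-\widetilde\rho_j=\operatorname{Re}\big(2\langle V^{2N}u_j,u_j\rangle+\langle V^{3N}u_j,u_j\rangle\big).
\end{equation}
The main estimate is the following, with the convention $0/0=0$.

\begin{proposition}\label{prop:log}
If $|h|\le1$ and $\Lip(h)\le j^{2c}N$, then
\[
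\int_\A\int_\Xi\frac{G_j^2}{\rho_j+\rho_{j'}}\,d\xi\,d\alpha\lesssim j^{-1-\epsilon}.
\]
\end{proposition}

We first treat the orbits which come close to $Z$.

\begin{lemma}\label{lem:scar}
Let $h$ be as in Proposition \ref{prop:log}, and let $y\in J$. Let $P$ be an interval of integers contained in $[1,8N]$ or in $[-8N,0]$. Then $F=N^{-1/2}\sum_{n\in P}V_\xi^nh(y)$ satisfies
\[
\int_{\A\cap\G_j}\int_\Xi|F|^2\,\one_{\{|F|^2>j^{1-c}\rho_{j'}\}}\,d\xi\,d\alpha\lesssim j^{-c}.
\]
\end{lemma}

\begin{proof}
After removing a factor of modulus one,
\[
F(\xi)=N^{-1/2}\sum_{n\in P}e^{-i\xi t_n(\alpha)}h(y_n),
\]
where $t_n=\sum_{0<k<n}f(y_k)$ for $n\ge1$ and $t_n=-\sum_{n\le k<0}f(y_k)$ for $n\le0$. The term $f(y)$ no longer occurs, so \eqref{eq:single} is available. Divide $\Xi$ into equal \emph{windows} $W$ of length $\ell\asymp j^{-4c}/K\asymp j^{4/5}/N$.

\smallskip
\emph{Step 1: the large values lie on a thin set.} Fix $\alpha\in\A\cap\G_j$. Let $|\theta|\le\ell$, $|\eta|\le j^{-3c}/N$ and $0\le b<K$. We claim that
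\begin{equation}\label{eq:blocks}
F(\xi+\theta)=\sqrt{K/N}\sum_ne^{-i(\xi+\theta)t_n}\,u_{j'}(\xi,y_n+\eta)+O_{L^2(\Xi)}(j^{-c}),
\end{equation}
where the sum is over $n\equiv b\pmod K$ with $\{n,\dots,n+K-1\}\subset P$.

By \eqref{eq:LS}, the incomplete blocks contribute $O(\sqrt{K/N})$. Within a complete block, the phase changes by $O(\ell K)$ when $\theta$ is omitted, by \eqref{eq:time}. Moving $y_n$ by $\eta$ changes the phases and the values of $h$ by $O(|\eta|j^{2c}N)$, by \eqref{eq:Koksma} and \eqref{eq:single}. Both changes are $O(j^{-c})$, so \eqref{eq:LS} proves the claim.

The numbers $t_n$ in \eqref{eq:blocks} are $K$-separated. By the large sieve in $\theta$, the integral over $|\theta|\le\ell$ of the squared modulus of the main term is
\[
\lesssim N^{-1}\sum_n|u_{j'}(\xi,y_n+\eta)|^2 .
\]
The arcs of radius $j^{-3c}/N$ around the points $y_n$ are disjoint. So the average of this bound over $b$ and $\eta$ is $O(j^{3c}\rho_{j'}(\xi)/K)$.

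For $\xi\in W$ we have $W\subset[\xi-\ell,\xi+\ell]$. We now average also over $\xi\in W$, and use
\[
\frac1\ell\int_W\rho_{j'}\le2\inf_W\rho_{j'}+2\ell\int_W\|\partial_\xi u_{j'}\|^2,
\qquad\int_\Xi\|\partial_\xi u_{j'}\|^2\lesssim K^2 .
\]
The second inequality follows from \eqref{eq:LS} and $f\in L^2$. We obtain numbers $e_W\ge0$ with
\[
\int_W|F|^2\le Cj^{3c}K^{-1}\inf_W\rho_{j'}+e_W,\qquad\sum_We_W\lesssim j^{-2c}+j^{3c}\ell K\lesssim j^{-c}.
\]
The windows with $\int_W|F|^2\le2e_W$ contribute $O(j^{-c})$ in total. Let $E_\alpha$ be the part of $\{|F|^2>j^{1-c}\rho_{j'}\}$ lying in the other windows. Markov's inequality gives
\begin{equation}\label{eq:thin}
|E_\alpha\cap W|\lesssim j^{4c}/N\qquad\text{for every window }W .
\end{equation}
For $\alpha\notin\A\cap\G_j$ put $E_\alpha=\emptyset$.

\smallskip
\emph{Step 2: dispersion.} Divide the circle of parameters into equal arcs of length $\asymp j^{-1/2}N^{-2}$. It suffices to show that $\int_{E_\alpha}|F|^2$ has mean $O(j^{-c})$ on each of them. Consider an arc containing some $\alpha_0\in\A\cap\G_j$, and write $\tau_n=t_n(\alpha_0)$.

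On this arc the points $y_k$ move by $O(j^{-1/2}/N)$. Taylor's formula, summation by parts and \eqref{eq:Koksma}--\eqref{eq:single} give
\begin{align*}
t_n(\alpha)&=\tau_n+\tfrac12(\alpha-\alpha_0)\kappa n^2\log N+O(j^{2c-1/2})\\
&=\tau_n+\beta\tau_n^2/N^2+O(j^{2c-1/2}).
\end{align*}
Here $\beta=(\alpha-\alpha_0)\kappa N^2\log N/(2\bar f^{\,2})$. Since $\kappa\ne0$, it ranges over an interval containing $0$ of length $\asymp j^{1/2}$. The values $h(y_n)$ also change by $O(j^{2c-1/2})$.

Choose a bump $\chi_0$ supported in $[-\frac12,\frac12]$ with $\widehat\chi_0\ne0$ on $\Xi$, and put
\[
\phi(t)=N^{-1/2}\sum_{n\in P}h(y+n\alpha_0)\chi_0(t-\tau_n).
\]
Then $\|\phi\|_2\lesssim1$. Fix a real $\chi\in C_c^\infty(\R)$, independent of $j$, with $\chi(t/N)=1$ on the support of $\phi$. Define
\[
Q_\beta\phi(\xi)=\int e^{-i\xi(t+\beta t^2/N^2)}\chi(t/N)\phi(t)\,dt .
\]
By \eqref{eq:LS}, $\|\widehat\chi_0F-Q_\beta\phi\|_{L^2(\Xi)}\lesssim j^{2c-1/2}$.

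The operator $Q_\beta Q_{\beta'}^*$ has kernel
\[
N\int e^{-i(N(\xi-\xi')s+(\xi\beta-\xi'\beta')s^2)}\chi(s)^2\,ds .
\]
If $|\xi-\xi'|\le\ell$, then $\xi\beta-\xi'\beta'=\xi(\beta-\beta')+O(1)$, and van der Corput's lemma bounds the kernel by $CN(1+|\beta-\beta'|)^{-1/2}$. If $|\xi-\xi'|>\ell$, the linear term dominates, since $N\ell\asymp j^{4/5}$. Two integrations by parts then give the bound $CN(N|\xi-\xi'|)^{-2}$.

Consider the operator $\mathcal Q\phi(\beta,\xi)=\one_{E_\alpha}(\xi)Q_\beta\phi(\xi)$, with normalized Lebesgue measure in $\beta$. By \eqref{eq:thin} and Schur's test,
\[
\|\mathcal Q\|^2=\|\mathcal Q\mathcal Q^*\|\lesssim j^{4c}\big(j^{-1/4}+(N\ell)^{-2}\big)\lesssim j^{-c}.
\]
This gives the required bound on the mean of $\int_{E_\alpha}|F|^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:log}]
By \eqref{eq:G} it suffices to estimate $\langle u^+,u^-\rangle$, where $u^-=V^{-N}u_j$ and $u^+$ is $V^Nu_j$ or $V^{2N}u_j$. Thus $u^-$ involves the times $-N\le n<0$, while $u^+$ involves times in $[N,3N)$. Both have squared norm $\rho_j$.

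Let $M=M_{[-4N,4N]}$ and $B=\{M>j^{1-2\epsilon}N\}$. Integrating each summand and then using Markov's inequality, we get
\begin{equation}\label{eq:M}
\int\min\{M,jN\}\,d\lambda\lesssim N\log j,\qquad\lambda(B)\lesssim j^{-1+3\epsilon}.
\end{equation}
Let $w\asymp j^{\epsilon-1}/N$. Write $1=\sum_I\vartheta_I^2$, where the $\vartheta_I$ are translates of a fixed smooth bump rescaled by $w$, and are supported in arcs $I$ of length $2w$ with bounded overlap. Call $I$ \emph{regular} if $I\not\subset B$. Then
\begin{equation}\label{eq:split}
|\langle u^+,u^-\rangle|\le\sum_{I\text{ regular}}|\langle\vartheta_Iu^+,\vartheta_Iu^-\rangle|+\|\one_Bu^+\|\,\|\one_Bu^-\| .
\end{equation}

\smallskip
\emph{The regular arcs.} Choose $x^I\in I\setminus B$ with $M(x^I)\le\inf_IM+N$. On $I$, replace each $S_n(f)$ by its linearization at $x^I$, and each $h\circ R^n$ by its value at $x^I$. By \eqref{eq:Koksma} the phases change by $O(w^2(N+M(x^I))^2)$. The amplitudes change by $O(j^{2c+\epsilon-1})$. Note that $w(N+M(x^I))\lesssim j^{-\epsilon}$. By \eqref{eq:LS} and \eqref{eq:M}, the squared errors in $\vartheta_Iu^\pm$, summed over $I$ and integrated over $\Xi$, are
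\[
\lesssim\sum_Iw\cdot w^4(N+M(x^I))^4+j^{4c+2\epsilon-2}
\lesssim j^{-3\epsilon}\,wN\log j+j^{4c+2\epsilon-2}\lesssim j^{-1-\epsilon}.
\]

Regard $I$ as an interval in $\R$. Put $p=\frac12\kappa N\log N$ and $v_I^\pm=e^{i\xi p(x-x^I)}\vartheta_Iu^\pm$. After linearization, the $n$th term of $v_I^\pm$ oscillates in $x$ with frequency $\xi(p-S_n(f')(x^I))$. By \eqref{eq:Koksma} this frequency has modulus $\asymp j^\epsilon/w$. It has one sign for all terms of $v_I^+$ and the opposite sign for all terms of $v_I^-$.

Let $\Pi^\pm$ be the Fourier projections of $L^2(\R)$ onto the corresponding half-lines. The projection $\Pi^\mp$ sends the $n$th linearized term of $v_I^\pm$ to $N^{-1/2}e^{-i\xi S_n(f)(x^I)}b_n(\xi)$, where $\|b_n\|_{C^1(\Xi)}\lesssim w^{1/2}/j$ because the bump is smooth. Hence \eqref{eq:LS} and the error bound above give
\[
\int_\Xi e(\xi)\,d\xi\lesssim j^{-1-\epsilon},\qquad
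e:=\sum_{I\text{ regular}}\big(\|\Pi^-v_I^+\|^2+\|\Pi^+v_I^-\|^2\big).
\]
Since $\langle v_I^+,v_I^-\rangle=\langle\Pi^-v_I^+,v_I^-\rangle+\langle v_I^+,\Pi^+v_I^-\rangle$, the square of the sum in \eqref{eq:split} is at most $2\rho_je$. This part therefore satisfies the claimed bound.

\smallskip
\emph{The set $B$.} By \eqref{eq:LS} and \eqref{eq:M},
\begin{equation}\label{eq:Bmass}
\int_\Xi\|\one_Bu^-\|^2d\xi\lesssim j^{-1+3\epsilon}.
\end{equation}
As $\|\one_Bu^+\|^2\le\rho_j$, the parameters outside $\G_j$ contribute $O(j^{-1+3\epsilon-c})$.

Let $\alpha\in\A\cap\G_j$. On $B$ the maximal summand makes up more than half of $M$, so $B\subset\bigcup_{|k|\le4N}(J-k\alpha)$. For $y\in J$, the number $|u^+(y-k\alpha)|$ is at most the sum of two numbers $|F|$ of the kind in Lemma \ref{lem:scar}, with intervals $P$ depending only on $k$. We integrate over $y$ and sum over $k$, noting that $N\lambda(J)\lesssim j^{2\epsilon-1}$. The lemma gives a function $e'\ge0$ with
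\[
\|\one_Bu^+\|^2\le Cj^{2\epsilon-c}\rho_{j'}+e',\qquad
\int_{\A\cap\G_j}\int_\Xi e'\,d\xi\,d\alpha\lesssim j^{-1+2\epsilon-c}.
\]
Therefore
\[
\frac{\|\one_Bu^+\|^2\|\one_Bu^-\|^2}{\rho_j+\rho_{j'}}\le Cj^{2\epsilon-c}\|\one_Bu^-\|^2+e' .
\]
By \eqref{eq:Bmass}, the integral of the right-hand side is $O(j^{-1+5\epsilon-c})=O(j^{-1-\epsilon})$.
\end{proof}

To sum over the scales we use a standard inequality for the real Hardy space $H^1(\R)$. If finitely many $F_j\in L^1(\R)$ have Fourier transforms supported in $\{2^j/a\le|t|\le a2^j\}$, then
\begin{equation}\label{eq:H1}
\Big\|\max_l\Big|\sum_{j\le l}F_j\Big|\Big\|_1\le C_a\Big\|\Big(\sum_j|F_j|^2\Big)^{1/2}\Big\|_1 .
\end{equation}
Indeed, after splitting the indices into residue classes we may assume that the supports are far apart. The right-hand side bounds the $H^1$ norm of $\sum F_j$, by the Littlewood--Paley characterization \cite[1.6.3 and 5.2.4]{Tr}. Each partial sum is the convolution of $\sum F_j$ with a dilate of one Schwartz function. So the left-hand side is bounded by that norm, by the maximal characterization \cite[Theorem 11]{FS}.

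\begin{proof}[Proof of Theorem \ref{thm:log}]
Let $0\le\Theta\le1$ be smooth and supported in $\Xi$. Let $j_0$ be large, and let $|h|\le1$ and $\Lip(h)\le j_0^{2c}2^{j_0}$. Put
\[
H=\sup_{l\ge j_0}\Big|\sum_{j=j_0}^l\Theta G_j\Big|,\qquad
\mathcal E(\alpha)=\sum_{j\ge j_0}\int_\Xi\frac{G_j^2}{\rho_j+\rho_{j'}}\,d\xi .
\]
We will show that
\begin{equation}\label{eq:Hsmall}
\int_\A\|H\|_1\,d\alpha\lesssim j_0^{-\epsilon/3}.
\end{equation}

By \eqref{eq:VP}, $G_j$ is a combination with bounded coefficients of the integrals $\langle V^nh,h\rangle$, $N<|n|<4N$. Remove from these integrals the points $x$ with $d(x_k)<N^{-4}$ for some $|k|\le4N$. This changes $G_j$ by $O(N^{-2})$. By \eqref{eq:time}, the remaining frequencies satisfy $N\le|S_n(f)|\le CN$. Truncate also $\widehat\Theta$ smoothly to $[-N/2,N/2]$. We find functions $F_j$ as in \eqref{eq:H1} with $\|\Theta G_j-F_j\|_1\lesssim2^{-j}$.

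Restrict for the moment to $j,l\le j_1$, so that $\|H\|_1<\infty$. We have $\Theta\widetilde\rho_j\le2\Theta\rho_{j_0+1}+H$ for $j\ge j_0$, and $\rho_{j+1}=(\rho_j+\widetilde\rho_j)/2$. Hence
\[
\Theta\max_{j_0\le j\le j_1}(\rho_j+\rho_{j'})\lesssim H+\Theta\sum_{l=j_0'}^{j_0+1}\rho_l .
\]
The last sum has $O(\log j_0)$ terms. So \eqref{eq:H1} and the Cauchy--Schwarz inequality give
\[
\|H\|_1\lesssim\big(\|H\|_1+\log j_0\big)^{1/2}\mathcal E^{1/2}+2^{-j_0}.
\]
It follows that $\|H\|_1\lesssim\mathcal E+(\mathcal E\log j_0)^{1/2}+2^{-j_0}$, uniformly in $j_1$. Proposition \ref{prop:log} gives $\int_\A\mathcal E\lesssim j_0^{-\epsilon}$. Letting $j_1\to\infty$ proves \eqref{eq:Hsmall}.

Every Lipschitz $h$ with $|h|\le1$ is admissible for large $j_0$. For almost every $\alpha\in\A$, the functions $\Theta\widetilde\rho_j$ are then dominated by an integrable function. Hence $\Theta\widehat\Gamma_{h,h}$ is absolutely continuous for every $\Psi$, and
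\begin{equation}\label{eq:dom}
\Theta\,\big|\widehat\Gamma_{h,h}-|\widehat\psi|^2\widetilde\rho_{j_0}\big|\le|\widehat\psi|^2H .
\end{equation}
Using countably many $h$, $\Xi$ and $\Theta$, we get condition (a) of Lemma \ref{lem:crit} for almost every $\alpha$.

For condition (b), take the random functions of Lemma \ref{lem:random} with $Y=\T$ and $w\asymp j_0^{-2c}2^{-j_0}$. They do not depend on $\alpha$. For $\alpha\in\G_{j_0}$, that lemma applies to the weights in \eqref{eq:VP} with $W=j_0^{-c}2^{-j_0}$. So the polarization of $\widetilde\rho_{j_0}$ at $(h_a,h_b)$ differs from $\delta_{ab}$ by $O(j_0^{-c/2})$ in expectation. Apply \eqref{eq:Hsmall} and \eqref{eq:dom} to fixed multiples of $h_a+i^kh_b$, $0\le k\le3$. This gives
\[
\int_\A\mathbb E\sum_{a,b\le D}\big\|\Theta\big(\widehat\Gamma_{h_a,h_b}-\delta_{ab}|\widehat\psi|^2\big)\big\|_1\,d\alpha\longrightarrow0
\qquad(j_0\to\infty).
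\]
Along a subsequence the integrand tends to zero for almost every $\alpha\in\A$. Using countably many $D$, $\Xi$ and $\Theta$, we get (b) for almost every $\alpha$. Lemma \ref{lem:crit} completes the proof.
\end{proof}

\end{document}
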